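# Localizable quantum measurements and groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which ideal measurements can be performed by separated parties who share entanglement but do not communicate. For any number of parties and projectors of any rank, a measurement superoperator is localizable if and only if its eigenspaces are compatible with gradings of the local matrix algebras by finite groups. For two parties we obtain a normal form in which the measured quantity is a product of group elements. Shared randomness, shared entanglement, approximate protocols and commuting-operator protocols then correspond exactly to abelian, finite, hyperlinear and arbitrary groups, while causality requires only a cancellation law. It follows that no algorithm decides whether a causal measurement is localizable, even when it is diagonal in a product basis. On $n$ qubits, the localizable complete measurements are exactly the stabilizer measurements, up to local unitaries.

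## I. Introduction

Which quantities can be measured at one instant, without disturbing their eigenstates, when the parts of the system are far apart? An ideal measurement with orthogonal projectors $E_a$ acts, until its outcome is read, as the superoperator

$$\mathcal E(\rho)=\sum_a E_a\rho E_a. \tag{1}$$

Beckman, Gottesman, Nielsen and Preskill [1] called a superoperator *causal* if it cannot be used to signal, and *localizable* if it can be implemented with shared entanglement and no communication. Their central result is that some causal superoperators, including some of the form (1), are not localizable. They classified the causal bipartite measurements that are *complete*, meaning that every $E_a$ has rank one, and they found a necessary condition for localizability.

Here we give a necessary and sufficient condition, for every rank and every number of parties. For two parties, the outcome must be a product $xhy$ in a group, where $x$ is a classical variable of Alice, $y$ is one of Bob, and $h$ labels a generalized Bell state. The resource determines which groups are allowed.

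| Implementation | Group |
|---|---|
| Shared randomness | abelian |
| Shared entanglement, exact | finite |
| Shared entanglement, arbitrarily small error | hyperlinear |
| Commuting local algebras, as in algebraic field theory | arbitrary |

It has long been known that sums and modular sums of local observables can be measured [2], and that many other measurements would permit signaling [3]. The one-way version of the problem was settled in [4]. The restrictions largely disappear if the state may be destroyed [5].

The closest earlier results concern complete bipartite measurements. Akibue and Miyazaki [6] classified the localizable bases containing a vector of full Schmidt rank and conjectured the general form, which Younis [7] then proved. That classification is the rank-one, two-party, exact case of ours. It does not cover degenerate observables, more parties or approximation, and infinite groups appear only when the observable is degenerate.

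For general superoperators, separations and undecidability results follow from the theory of nonlocal games [8,9], and they have been carried over to field theory [10]. Those results do not determine what happens for ideal measurements. Our correspondence between resources and groups parallels the one for linear system games [8,11]. From that literature we borrow truncation of the Schmidt spectrum [11] and the use of amenable traces [12].

In §II we define the resources and characterize causal measurements. In §III we examine the ancilla, and in §IV we prove the classification for $n$ parties. The bipartite normal form is derived in §V. In §VI we separate the classes and prove undecidability, and §VII concludes. Approximate protocols are treated in the Appendix.

## II. Causality and localizability

### A. Protocols

The system space $\mathcal H=\mathcal H_1\otimes\cdots\otimes\mathcal H_n$ is finite dimensional. The projectors $E_a$ are nonzero and sum to $I$, and $S_a$ denotes the range of $E_a$. We identify a measurement with its superoperator (1).

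**Definition.** *A **protocol** consists of a unit vector $\varphi$ in a Hilbert space $\mathcal K$, mutually commuting von Neumann algebras $\mathcal M_1,\dots,\mathcal M_n$ on $\mathcal K$, and unitaries $U_i\in B(\mathcal H_i)\otimes\mathcal M_i$. With $U=U_1\cdots U_n$, it implements*

$$\rho\mapsto \mathrm{tr}_{\mathcal K}\big[U(\rho\otimes|\varphi\rangle\langle\varphi|)U^\dagger\big].$$

We consider four classes of superoperators.

- $\mathsf R$ consists of the convex combinations of product superoperators.
- $\mathsf L$ consists of the *localizable* superoperators of [1]. These have a protocol with $\mathcal K=\bigotimes_i\mathcal K_i$ and $\mathcal M_i=B(\mathcal K_i)$, where the $\mathcal K_i$ may be infinite dimensional.
- $\overline{\mathsf L}$ is the closure of $\mathsf L$.
- $\mathsf C$ consists of the superoperators implemented by any protocol.

We have $\mathsf R\subseteq\mathsf L\subseteq\overline{\mathsf L}\subseteq\mathsf C$. The last inclusion is recalled in the Appendix. Every member of $\mathsf C$ is causal across every bipartition $A|B$, because for an operator $X$ on $\mathcal H_A$, the operator $U^\dagger XU=U_A^\dagger XU_A$ acts trivially on $\mathcal H_B$.

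### B. Causal measurement superoperators

Given a bipartition, we identify a vector $\sum\psi_{jk}|j\rangle|k\rangle$ with the matrix $\psi$. Alice's operators act by left multiplication, Bob's act by right multiplication, and $\langle\chi|\psi\rangle=\mathrm{tr}\,\chi^\dagger\psi$. Each $S_a$ is then a space of matrices, and an expression such as $S_aS_b^\dagger S_c$ denotes the span of the corresponding products.

**Theorem 1.** *A bipartite measurement is causal if and only if, for all $b$ and $c$,*

$$S_bS_b^\dagger S_c\subseteq S_c,\qquad S_cS_b^\dagger S_b\subseteq S_c. \tag{2}$$

**Proof.** We show that the first inclusion holds exactly when Bob cannot signal Alice. The second is symmetric. By Theorem 2 of [1], Bob cannot signal if and only if $\mathrm{tr}_B\circ\mathcal E=\mathcal F\circ\mathrm{tr}_B$ for some linear map $\mathcal F$. Since $\mathcal E$ is self-dual, this is equivalent to $\mathcal E$ preserving the space $B(\mathcal H_A)\otimes I$.

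Suppose this holds, and take $\psi,\chi\in S_b$. Since $\mathcal E$ fixes $|\psi\rangle\langle\chi|$, the map $\mathcal F$ fixes its partial trace $X=\psi\chi^\dagger$. Write $\mathcal E(X\otimes I)=X'\otimes I$. Taking the partial trace gives $X'=\mathcal F(X)=X$. So $X\otimes I$ is fixed by $\mathcal E$ and preserves every $S_c$.

Conversely, assume the first inclusion and let $\mathcal N=\sum_bS_bS_b^\dagger$. If $X\in\mathcal N$, then $X\otimes I$ preserves every $S_c$ and is fixed by $\mathcal E$. If $X$ is orthogonal to $\mathcal N$, then $\langle\chi|X\otimes I|\psi\rangle=\mathrm{tr}(X\psi\chi^\dagger)=0$ for all $\psi,\chi\in S_b$, so $\mathcal E(X\otimes I)=0$. Thus $\mathcal E$ preserves $B(\mathcal H_A)\otimes I$. ∎

Equation (2) resembles the cancellation rules $bb^{-1}c=c=cb^{-1}b$. We will see that a protocol exists exactly when these rules come from a group.

## III. The ancilla of a local protocol

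Fix a bipartite protocol that implements (1). Write $\mathcal M$ for Alice's algebra, so that Bob's lies in the commutant $\mathcal M'$. By uniqueness of the Stinespring dilation,

$$J\psi:=U(\psi\otimes\varphi)=\sum_aE_a\psi\otimes\varphi_a$$

for orthonormal vectors $\varphi_a$. For $X\in B(\mathcal H_A)$, the operator $\delta(X)=U_A(X\otimes I)U_A^\dagger$ lies in $B(\mathcal H_A)\otimes\mathcal M$ and satisfies

$$\delta(X)J=JX. \tag{3}$$

Let $\mu_a$ and $\nu_a$ be the states that $\varphi_a$ defines on $\mathcal M$ and $\mathcal M'$. The support $p_a\in\mathcal M$ of $\mu_a$ is the projector onto the closure of $\mathcal M'\varphi_a$.

If $\nu_a=\nu_b$, the map $y\varphi_b\mapsto y\varphi_a$ for $y\in\mathcal M'$ defines a partial isometry $u_{ab}\in\mathcal M$ from $p_b$ to $p_a$. It is the only $u\in\mathcal M$ with $u=up_b$ and $u\varphi_b=\varphi_a$. Hence $u_{ba}=u_{ab}^\dagger$ and $u_{ab}u_{bc}=u_{ac}$.

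The next lemma extends Theorem 5 of [1]. In addition to producing a fourth eigenvector from three, it records how the four ancilla states are related.

**Lemma 1.** *(i) If $S_aS_b^\dagger\neq0$, the $*$-algebra generated by the matrix entries of $U_A$ contains a contraction $t$ with $t\varphi_b=\varphi_a$, and $\nu_a=\nu_b$. If $S_b^\dagger S_c\ne0$, Bob likewise has a contraction $s$ with $s\varphi_b=\varphi_c$, and $\mu_b=\mu_c$.*

*(ii) Let $\alpha\in S_a$, $\beta\in S_b$ and $\gamma\in S_c$, and suppose $\varepsilon=\alpha\beta^\dagger\gamma\ne0$. Then $\varepsilon$ lies in a single eigenspace $S_e$. Moreover $S_eS_c^\dagger\neq0$, $S_a^\dagger S_e\ne0$, and*

$$u_{ab}=u_{ec}. \tag{4}$$

**Proof.** (i) Choose $\alpha\in S_a$ and $\beta\in S_b$ with $\beta\alpha^\dagger\neq0$. Scale them so that the functional $f(X)=\langle\alpha|X\otimes I|\beta\rangle=\mathrm{tr}(X\beta\alpha^\dagger)$ has norm one, and choose $X$ with $\|X\|=f(X)=1$. Put

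$$t=(f\otimes\mathrm{id})(\delta(X)). \tag{5}$$

By the singular value decomposition, $f$ is a convex combination of matrix elements between unit vectors, so $\|t\|\le1$. By (3),

$$t\varphi_b=(\langle\alpha|\otimes I)\,\delta(X)J\beta=(\langle\alpha|\otimes I)\,JX\beta=\varphi_a.$$

A contraction that preserves the norm of $\varphi_b$ satisfies $t^\dagger t\varphi_b=\varphi_b$. So for $y\in\mathcal M'$ we get $\nu_a(y)=\langle\varphi_b|y\,t^\dagger t|\varphi_b\rangle=\nu_b(y)$. Bob's statement is proved in the same way.

(ii) By (i), both $u_{ab}$ and $s$ exist. The projector $r$ onto the range of $\beta$ is a polynomial in $\beta\beta^\dagger$, so $r\gamma\in S_c$ by (2). Replacing $\gamma$ by $r\gamma$ does not change $\varepsilon$. We may therefore assume $\gamma=\beta Y$ for some matrix $Y$.

Let $X=\alpha\beta^\dagger$. By (2) we have $X\beta\in S_a$, so (3) gives

$$\delta(X)(\beta\otimes\varphi_b)=X\beta\otimes u_{ab}\varphi_b.$$

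Apply $s$ and right multiplication by $Y$. Both commute with Alice's operators, so

$$\delta(X)(\gamma\otimes\varphi_c)=\varepsilon\otimes u_{ab}\varphi_c.$$

By (3), the left side is $\sum_eE_e\varepsilon\otimes\varphi_e$. Thus $\varphi_e=u_{ab}\varphi_c$ whenever $E_e\varepsilon\neq0$, and this can hold for only one $e$.

Since $\mathrm{tr}(\varepsilon^\dagger\alpha\beta^\dagger\gamma)\neq0$, both $\varepsilon\gamma^\dagger$ and $\alpha^\dagger\varepsilon$ are nonzero. In particular $u_{ec}$ is defined. Since $p_b=p_c$, its uniqueness gives (4). ∎

## IV. Localizable measurement superoperators are graded

A *grading* of a matrix algebra by a group is a decomposition $\bigoplus_g\mathcal A_g$, orthogonal in the Hilbert–Schmidt inner product, with $\mathcal A_g\mathcal A_h\subseteq\mathcal A_{gh}$ and $\mathcal A_g^\dagger=\mathcal A_{g^{-1}}$. Elements of $\mathcal A_g$ are *homogeneous of degree* $g$. The identity always has degree $1$.

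**Definition.** *A measurement is **graded** by groups $\Gamma_1,\dots,\Gamma_n$ if there are gradings $B(\mathcal H_i)=\bigoplus_{g\in\Gamma_i}\mathcal A^i_g$, an action of $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$ on a set $\Omega$, and distinct labels $\omega_a\in\Omega$, such that*

$$\mathcal A^i_g\,S_\omega\subseteq S_{g\omega}. \tag{6}$$

*Here $S_\omega=S_a$ if $\omega=\omega_a$, and $S_\omega=0$ if $\omega$ is not a label.*

For example, the syndrome measurement of a stabilizer code is graded. The Pauli matrices are homogeneous and $\Omega$ is the set of syndromes.

**Theorem 2.** *A measurement on any number of parties belongs to*

*(a) $\mathsf C$ if and only if it is graded;*

*(b) $\mathsf L$ if and only if it is graded by finite groups;*

*(c) $\mathsf R$ if and only if it is graded by finite abelian groups.*

Two remarks will be useful. First, all labels lie in one orbit, because the sum of the $S_\omega$ over an orbit is invariant under every $B(\mathcal H_i)$. So we may take $\Omega=\Gamma/N$ for a subgroup $N$.

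Second, a grading can be *coarsened*. Suppose an equivariant map $\Omega\to\Omega'$ keeps the labels distinct, and $\Gamma_i$ acts on $\Omega'$ through a quotient $\Gamma_i'$. Merging homogeneous components then shows that the measurement is graded by the $\Gamma_i'$.

### A. From a grading to a protocol

Let $\pi$ be the permutation representation of $\Gamma$ on $\mathcal K_0=\ell^2(\Omega)$. Define

$$J_0\psi=\sum_aE_a\psi\otimes|\omega_a\rangle,\qquad \delta_i(X)=\sum_{g\in\Gamma_i}X_g\otimes\pi(g),$$

where $X_g$ is the component of $X\in B(\mathcal H_i)$ in $\mathcal A^i_g$. Each $\delta_i$ is a unital $*$-homomorphism, and (6) gives $\delta_i(X)J_0=J_0X$. Thus $J_0$ encodes $\mathcal H$ in such a way that each party can act locally on its own encoded subsystem. The parties will share an encoded state and swap their inputs into the code.

Let $\mathcal H'$ be a copy of $\mathcal H$, and prepare the ancilla $\mathcal H'\otimes\mathcal K_0$ in the state $J_0\chi$, for any unit vector $\chi$. Party $i$ holds the algebra $B(\mathcal H_i')\otimes\pi(\Gamma_i)''$ and applies

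$$W_i=\sum_{j,k}|j\rangle\langle k|\otimes\delta_i(|k\rangle\langle j|). \tag{7}$$

This operator is unitary, being the image of the swap under $\mathrm{id}\otimes\delta_i$. It satisfies $W_i(I\otimes J_0)=(I\otimes J_0)\,\mathrm{SWAP}_i$, so

$$W_1\cdots W_n(\psi\otimes J_0\chi)=\chi\otimes J_0\psi.$$

Each party now exchanges $\mathcal H_i$ with $\mathcal H_i'$. This leaves $\mathcal H\otimes\mathcal K_0$ in the state $J_0\psi$, so the protocol implements (1).

If the groups are finite, take instead $\mathcal K_0=\bigotimes_i\ell^2(\Gamma_i)$, with $\Gamma_i$ acting on its own factor by left translation. Represent a coset $\omega\in\Gamma/N$ by

$$|\omega\rangle=|N|^{-1/2}\sum_{(g_1,\dots,g_n)\in\omega}|g_1\rangle\otimes\cdots\otimes|g_n\rangle. \tag{8}$$

These vectors are orthonormal and $\pi(g)|\omega\rangle=|g\omega\rangle$. The same protocol therefore works with a tensor product ancilla.

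If the groups are also abelian, let $\lambda$ be a character of $\Gamma/N$ and put $D_\lambda=\sum_a\lambda(\omega_a)E_a$. By (6), $D_\lambda XD_\lambda^\dagger=\lambda(g)X$ for $X\in\mathcal A^i_g$. Conjugation by $D_\lambda$ thus restricts to an automorphism of each $B(\mathcal H_i)$, so $D_\lambda$ is a product unitary. Averaging $D_\lambda\rho D_\lambda^\dagger$ over $\lambda$ gives (1). This proves the three "if" statements.

### B. From a protocol to a grading

Fix a protocol and a reference outcome $o$. We apply §III to the cut between party $i$ and the rest, omitting the index $i$ where possible.

Call a partial isometry $u\in\mathcal M$ an *arrow* from a normal state $\mu$ to a state $\mu'$ if $u^\dagger u$ is the support of $\mu$ and $\mu'=\mu(u^\dagger\,\cdot\,u)$. Arrows can be composed and inverted, and $u_{ab}$ is an arrow from $\mu_b$ to $\mu_a$. The arrows from $\mu_o$ to itself form a group $G_i$ with identity $p_o$.

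Since the eigenspaces together span all matrices,

$$\text{for all }a,c\text{ there is }b\text{ with }S_aS_b^\dagger S_c\neq0. \tag{9}$$

Taking $c=o$, Lemma 1 gives $\mu_b=\mu_o$, so $u_{ab}$ is an arrow from $\mu_o$ to $\mu_a$. Choose arrows $v_a$ from $\mu_o$ to $\mu_a$, with $v_a=v_b$ whenever $\mu_a=\mu_b$. Choose also integers $\ell_a$, with $\ell_a=\ell_b$ exactly when $\mu_a=\mu_b$. Whenever $S_aS_b^\dagger\ne0$, define

$$g_{ab}=\big(v_a^\dagger u_{ab}v_b,\ \ell_a-\ell_b\big)\in G_i\times\mathbb Z.$$

Let $\Gamma_i$ be the group these elements generate, and let $\mathcal A_g$ be the sum of the spaces $S_aS_b^\dagger$ with $g_{ab}=g$. In the situation of Lemma 1(ii) we have $\mu_a=\mu_e$ and $\mu_b=\mu_c$, so (4) gives

$$g_{ab}=g_{ec}. \tag{10}$$

*The spaces $\mathcal A_g$ form a grading.* They span $B(\mathcal H_i)$, and $g_{ba}=g_{ab}^{-1}$ gives the rule for adjoints. If $\alpha\beta^\dagger\in S_aS_b^\dagger$ and $\varepsilon\gamma^\dagger\in S_eS_c^\dagger$ are not orthogonal, then $\mathrm{tr}(\varepsilon^\dagger\alpha\beta^\dagger\gamma)\ne0$. Lemma 1 then places $\alpha\beta^\dagger\gamma$ in $S_e$, and the two degrees agree by (10). Finally, consider a nonzero product $(\alpha\beta^\dagger)(\gamma\zeta^\dagger)$ with $\zeta\in S_z$. It lies in $S_eS_z^\dagger$, where $S_e$ contains $\alpha\beta^\dagger\gamma$, and $g_{ez}=g_{ec}g_{cz}=g_{ab}g_{cz}$.

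*The labels.* Let $P=\prod_ip_o^i$. The groups $G_i$ commute with each other and act unitarily on $P\mathcal K$. So $\Gamma$ acts on $\Omega=P\mathcal K\times\mathbb Z^n$, with the integer part of $\Gamma_i$ translating the $i$th coordinate. Put

$$\omega_a=\Big(\prod_i(v^i_a)^\dagger\varphi_a,\ (\ell^1_a,\dots,\ell^n_a)\Big).$$

The integers determine the $v_a^i$, and applying $\prod_iv_a^i$ to the vector recovers $\varphi_a$. Hence the labels are distinct.

Suppose $0\neq\alpha\beta^\dagger\gamma\in S_e$ for the cut at party $i$. Then $\nu_e=\nu_c$, so $\mu_e^j=\mu_c^j$ for every $j\neq i$. Together with $u_{ec}\varphi_c=\varphi_e$, this gives $g_{ec}\omega_c=\omega_e$. By (10), $g_{ab}\omega_c=\omega_e$, which is (6). This proves (a).

*Finite groups.* Suppose $\mathcal M_i=B(\mathcal K_i)$. Then $\mu_o^i$ has a density operator, and $G_i$ commutes with it. Its spectral projector $Q_i$ for the interval $[\eta,1]$ has finite rank, and $Q=\bigotimes_iQ_i$ tends strongly to $P$ as $\eta\to0$. For small $\eta$, applying $Q$ is an equivariant map that keeps the labels distinct. So we may take $\Omega=\mathbb C^D\times\mathbb Z^n$.

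We now use Mal'cev's argument [13]. Let $\mathcal O\subset\mathbb C$ be the ring generated by:

- the matrix entries of the generators of the $\Gamma_i$ and of their inverses;
- the coordinates of the labels;
- the reciprocals of all nonzero differences between those coordinates.

This ring is finitely generated, so its quotient by a maximal ideal is a finite field. Reduce the vectors in $\mathcal O^D$ modulo that ideal, and reduce the integers modulo a large number. This maps the orbit of the labels equivariantly to a finite set and keeps the labels distinct. Coarsening proves (b).

*Abelian groups.* Suppose $\mathcal E$ is a finite mixture of product superoperators, indexed by $k$. Dilating each factor gives a finite-dimensional protocol with

$$\mathcal K=\bigoplus_k\bigotimes_i\mathcal K_i^k,\qquad \mathcal M_i=\bigoplus_kB(\mathcal K_i^k),$$

in which each component $\varphi^k$ of $\varphi$ is a product vector. For $0\neq\psi\in S_o$, local unitaries take $\psi\otimes\varphi^k$ to $\psi\otimes\varphi_o^k$. Comparing Schmidt ranks across each cut shows that $\varphi_o^k$ is also a product vector. So $p_o^i$ has rank one in each summand of $\mathcal M_i$, and $G_i\subset p_o^i\mathcal M_ip_o^i$ is abelian. Mal'cev's argument now yields finite abelian groups. This completes the proof of Theorem 2. ∎

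The proof shows that a finite-dimensional ancilla suffices for every localizable measurement. It also shows how to obtain the outcome. The parties measure their registers in (8) and later pool the classical results, whose coset is $\omega_a$.

### C. Complete measurements and qubits

A *nice error basis* [14] is an orthogonal basis of $B(\mathbb C^d)$ consisting of unitaries $\sigma_h$, indexed by a group $T$ of order $d^2$, with $\sigma_1=I$ and $\sigma_h\sigma_{h'}\propto\sigma_{hh'}$. The following lemma is a unitary version of the structure theorem for graded matrix algebras [15].

**Lemma 2.** *Let a full matrix algebra be graded by $G$, and write $I=P_1+\dots+P_m$ with minimal projectors $P_j\in\mathcal A_1$. The underlying space can be identified with $\mathbb C^m\otimes\mathbb C^d$ so that $P_j=|j\rangle\langle j|\otimes I$ and*

$$\deg\big(|j\rangle\langle k|\otimes\sigma_h\big)=x_jhx_k^{-1},$$

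*where $x_j\in G$ and $\{\sigma_h\}$ is a nice error basis indexed by a subgroup $T\le G$.*

**Proof.** If $0\ne X\in P_j\mathcal A_gP_k$, then $X^\dagger X$ and $XX^\dagger$ have degree $1$. By minimality they are multiples of $P_k$ and $P_j$. So $X$ is proportional to a unitary between the ranges of these projectors. Any other $X'$ in the same space has $X^\dagger X'\in\mathbb CP_k$, and is therefore a multiple of $X$.

Identify the range of $P_1$ with that of each $P_j$ by one such homogeneous unitary, and call its degree $x_j$. The nonzero spaces $P_1\mathcal A_hP_1$ are spanned by mutually orthogonal unitaries $\sigma_h$. These form a basis of the operators on the range of $P_1$, and their degrees form a group. ∎

**Corollary 1.** *For a complete measurement on any number of parties, membership in $\mathsf L$, $\overline{\mathsf L}$ and $\mathsf C$ are equivalent. They hold if and only if each party has a nice error basis that permutes the measurement basis up to phases. On $n$ qubits, they hold if and only if the basis is a stabilizer basis up to local unitaries.*

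**Proof.** Such error bases grade the measurement by finite groups, with $\Omega$ the set of basis rays.

Conversely, suppose the measurement is graded and apply Lemma 2 at party $i$. Each $P_k$ preserves the one-dimensional spaces $S_a$, so each basis vector lies in the range of a single $P_k$. Let $X$ and $Z$ be the shift and clock operators on $\mathbb C^m$. On any given basis vector, $X^rZ^s\otimes\sigma_h$ then acts as a single homogeneous operator. By (6), this nice error basis permutes the basis rays.

On a qubit, every nice error basis consists of the Pauli matrices, up to phases and a change of basis. The Pauli group modulo phases is abelian of order $4^n$, and it acts transitively on the $2^n$ rays. The rays therefore have a common stabilizer of order $2^n$, so they form a stabilizer basis. Conversely, the Pauli matrices permute every stabilizer basis. ∎

**Corollary 2.** *If each party holds one qubit, every measurement in $\mathsf C$, of any rank, belongs to $\mathsf R$.*

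**Proof.** In Lemma 2, either $(m,d)=(2,1)$ and the degrees that occur generate a cyclic group, or $(m,d)=(1,2)$ and they form a group of order four. So we may take each $\Gamma_i$ finitely generated and abelian. Then $\Gamma/N$ has a finite quotient in which the labels stay distinct. Coarsen and apply Theorem 2(c). ∎

## V. Two parties measure a product in a group

A *labeling* of a bipartite measurement in a group $G$ is an injective map $a\mapsto g_a\in G$ such that

$$S_aS_b^\dagger S_c\subseteq S_{g_ag_b^{-1}g_c}, \tag{11}$$

with the same convention as in (6). A countable group is *hyperlinear* if it embeds in the unitary group of a tracial ultraproduct of matrix algebras.

**Theorem 3.** *A bipartite measurement belongs to $\mathsf R$, $\mathsf L$, $\overline{\mathsf L}$ or $\mathsf C$ if and only if it has a labeling in a group that is, respectively, abelian, finite, hyperlinear or arbitrary.*

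*It has a labeling in $G$ if and only if, up to local unitaries, $\mathcal H_A=\mathbb C^m\otimes\mathbb C^d$, $\mathcal H_B=\mathbb C^{m'}\otimes\mathbb C^d$, and its projectors are the nonzero operators among*

$$E_g=\sum_{(j,h,k):\ x_jhy_k=g}|j\rangle\langle j|_A\otimes|k\rangle\langle k|_B\otimes|\Phi_h\rangle\langle\Phi_h|. \tag{12}$$

*Here $x_j,y_k\in G$, and $|\Phi_h\rangle=d^{-1/2}\sum_l\sigma_h|l\rangle\otimes|l\rangle$ for a nice error basis indexed by a subgroup $T\le G$.*

When the products $x_jhy_k$ are all distinct, (12) reduces to the family of [6,7]. When $d=1$ and $G$ is cyclic, it is a sum or modular sum as in [2].

**Proof.** *The normal form.* Given a labeling, let $\mathcal A_g$ be the sum of the $S_aS_b^\dagger$ with $g_ag_b^{-1}=g$. Let $\mathcal B_g$ be the sum of the $S_b^\dagger S_c$ with $g_b^{-1}g_c=g$. The spaces

$$\begin{pmatrix}\mathcal A_g&S_g\\ S_{g^{-1}}^\dagger&\mathcal B_g\end{pmatrix}$$

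grade the full matrix algebra of size $\dim\mathcal H_A+\dim\mathcal H_B$. Indeed, they span it, and (11) gives the product rule. They are orthogonal because $\mathrm{tr}(\varepsilon^\dagger\alpha\beta^\dagger\gamma)\neq0$ forces $g_e=g_ag_b^{-1}g_c$.

Apply Lemma 2, choosing each $P_j$ inside one of the two diagonal blocks. The upper right block acquires the orthogonal basis $|j\rangle\langle k|\otimes\sigma_h$, with degrees $x_jhy_k$, where $y_k=x_{m+k}^{-1}$. This is (12). Conversely, multiplying three such basis matrices verifies (11).

*Sufficiency.* Take $\Gamma_1=\Gamma_2=\Omega=G$, with the action $(g,h)\omega=g\omega h^{-1}$. Grade Alice's algebra by the $\mathcal A_g$, and assign degree $h$ to Bob's operator $\psi\mapsto\psi Y$ when $Y\in\mathcal B_{h^{-1}}$. Then (6) holds and Theorem 2 applies. In the abelian case, we first pass to a finite quotient of the group generated by the labels, chosen to keep them distinct.

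*Necessity.* Fix a protocol. Let *rows* be the equivalence classes of outcomes generated by the relation $S_b^\dagger S_c\neq0$. Let *columns* be those generated by $S_aS_b^\dagger\neq0$. By Lemma 1, $\mu_a$ is constant on rows and $\nu_a$ is constant on columns. By (9), every row meets every column.

In each row choose a representative lying in the column of $o$. In each column choose a representative lying in the row of $o$. Write $a'$ for the representative of the row of $a$, and $a''$ for that of its column. Number the rows and the columns, and put

$$\kappa_a=u_{oa'}u_{aa''},\qquad g_a=\big(\kappa_a,\ \mathrm{row}(a),\ \mathrm{col}(a)\big). \tag{13}$$

Since $\mu_{a''}=\mu_o$ and $\mu_a=\mu_{a'}$, the operator $\kappa_a$ lies in Alice's group $G_1$ of §IV B. Thus $g_a\in G_1\times\mathbb Z^2$. From $g_a$ we recover $a'$, $a''$ and $\varphi_a=u_{a'o}\kappa_a\varphi_{a''}$, so the $g_a$ are distinct.

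In the situation of Lemma 1(ii), the pairs $a,b$ and $e,c$ each share a column, while $b,c$ and $a,e$ each share a row. By (4),

$$\kappa_a\kappa_b^{-1}=u_{oa'}u_{ab}u_{b'o}=u_{oe'}u_{ec}u_{c'o}=\kappa_e\kappa_c^{-1}.$$

The integer coordinates obey the same relation. Hence $g_e=g_ag_b^{-1}g_c$, and (13) is a labeling.

For $\mathcal E\in\mathsf R$, we saw that $G_1$ can be taken abelian. For $\mathcal E\in\mathsf L$, the group $G_1$ acts faithfully on a direct sum of finite-dimensional invariant spaces, namely the eigenspaces of a density operator on its support. By Mal'cev's theorem [13], finitely generated subgroups of $G_1\times\mathbb Z^2$ are then residually finite. So the labels remain distinct in some finite quotient. Both directions for $\overline{\mathsf L}$ are proved in the Appendix. ∎

## VI. Localizability of causal measurements is undecidable

By an *array* we mean a finite matrix $\Lambda(j,k)$ of symbols with no repetition in any row or column. It defines the measurement

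$$E_a=\sum_{\Lambda(j,k)=a}|j\rangle\langle j|\otimes|k\rangle\langle k|.$$

The spaces $S_bS_b^\dagger$ and $S_b^\dagger S_b$ consist of diagonal matrices, so every array measurement is causal by Theorem 1. Condition (11) becomes

$$g_{\Lambda(j,k)}=g_{\Lambda(j,k')}\;g_{\Lambda(j',k')}^{-1}\;g_{\Lambda(j',k)}\qquad\text{for all }j,j',k,k'. \tag{14}$$

In other words, the array must occur inside the multiplication table of $G$. The connection between such embeddings and word problems goes back to Evans, and was developed further by Hirsch and Jackson [16]. We use it in the following form.

**Lemma 3.** *From a finite presentation of a group $G_0$ and a word $w$, one can compute a finite list of arrays with the following property. For every group $G$, some array on the list has a labeling in $G$ if and only if some homomorphism $G_0\to G$ maps $w$ to a nontrivial element.*

**Proof.** Treat generators and their inverses as letters, and include the words $ss^{-1}$, for all letters $s$, among the relators. Let $F$ be the set of prefixes of the relators and of $w$, including the empty word $\emptyset$.

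Consider all partitions of $F$ into classes $[p]$ such that every relator lies in $[\emptyset]$ and $w$ does not. For each partition, list all arrays indexed by its classes, up to renaming symbols, that satisfy

$$\Lambda([p],[\emptyset])=\Lambda([\emptyset],[p]),\qquad \Lambda([p],[s])=\Lambda([ps],[\emptyset]).$$

The first condition is imposed for all $p\in F$, and the second whenever $s$ is a letter and $ps\in F$.

Given a homomorphism $\theta$ with $\theta(w)\ne1$, partition $F$ by the value of $\theta$. The array $\Lambda([p],[q])=\theta(p)\theta(q)$ is on the list and satisfies (14).

Conversely, given a labeling of a listed array, put $\theta(p)=g_{\Lambda([p],[\emptyset])}\,g_{\Lambda([\emptyset],[\emptyset])}^{-1}$. Equation (14) gives $\theta(ps)=\theta(p)\theta(s)$, and $\theta$ equals $1$ on every relator. So its values on the letters define a homomorphism. The symbols in column $[\emptyset]$ are distinct, so $\theta(w)\neq1$. ∎

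**Theorem 4.** *Among bipartite array measurements,*

$$\mathsf R\subsetneq\mathsf L\subsetneq\overline{\mathsf L}\subseteq\mathsf C\subsetneq\{\text{causal}\}.$$

*The remaining inclusion is strict if and only if there is a countable group that is not hyperlinear.*

Such a group is constructed in the recent preprint of Alekseev, Liu and Thom [17]. With their theorem, all four inclusions are strict. Nothing else in this paper depends on it.

**Proof.** Consider the two-qutrit arrays

$$\begin{pmatrix}1&2&3\\2&1&4\\3&5&1\end{pmatrix},\qquad\begin{pmatrix}1&2&4\\3&1&2\\5&3&6\end{pmatrix}.$$

The first is the table of products of the identity and two distinct transpositions of three objects, so it lies in $\mathsf L$. Equation (14) requires $g_4=g_2g_1^{-1}g_3$ and $g_5=g_3g_1^{-1}g_2$. These coincide in an abelian group, so the array is not in $\mathsf R$.

For the second array, (14) requires $g_1=g_3g_1^{-1}g_2=g_6$. It has no labeling, so it is causal but not in $\mathsf C$.

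The Baumslag–Solitar group $\langle s,t\mid ts^2t^{-1}=s^3\rangle$ is hyperlinear, and it has a nontrivial element $w$ that is trivial in every finite quotient [18]. By Lemma 3 and Theorem 3, some array on the corresponding list is in $\overline{\mathsf L}$, and none is in $\mathsf L$.

If every countable group is hyperlinear, Theorem 3 gives $\overline{\mathsf L}=\mathsf C$ for measurements. Suppose instead that some countable group is not hyperlinear. Hyperlinearity passes to direct limits and to countable subgroups of direct products [19]. By the first property, some finitely presented group is not hyperlinear. By the second, that group has a nontrivial element which is trivial in every hyperlinear quotient. Lemma 3 then supplies an array in $\mathsf C$ but not in $\overline{\mathsf L}$. ∎

**Theorem 5.** *For each of the classes $\mathsf L$, $\overline{\mathsf L}$ and $\mathsf C$, no algorithm decides whether a given array measurement belongs to it. No computable function of $N$ bounds the ancilla dimension needed to implement the localizable measurements on $\mathbb C^N\otimes\mathbb C^N$.*

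**Proof.** Slobodskoi proved that no algorithm decides whether a word in a finitely presented group is nontrivial in some finite quotient [20]. By Lemma 3 and Theorem 3, an algorithm for $\mathsf L$ would decide this.

Kharlampovich constructed a finitely presented solvable group with undecidable word problem [21], and solvable groups are hyperlinear [19]. If $w\neq1$ in this group, some array on the list is in $\overline{\mathsf L}$. If $w=1$, none is in $\mathsf C$. An algorithm for either class would therefore solve the word problem.

Finally, the existence of a protocol with a given ancilla dimension is a first-order statement about real numbers, which is decidable by Tarski's theorem. A computable bound on that dimension would make membership in $\mathsf L$ decidable. ∎

## VII. Conclusions

For ideal bipartite measurements, the gap between causality and localizability found in [1] now has an exact description. Causality is the cancellation law (2), while local implementation requires the group law (11). The type of group fixes the resource. In particular, some observables with a product eigenbasis can be measured with arbitrarily small error, but not exactly with any tensor product ancilla.

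For any number of parties, Theorem 2 classifies the measurements in $\mathsf R$, $\mathsf L$ and $\mathsf C$. On qubits, it shows that the group averaging used in [1] for stabilizer codes already produces every localizable measurement.

For three or more parties we have determined $\overline{\mathsf L}$ only for complete measurements and for qubits, where it coincides with $\mathsf L$. The general multipartite case remains open. So does the classification of localizable superoperators that are not measurements, since our argument depends on the eigenspaces being left undisturbed.

## Appendix: Approximate protocols and hyperlinear groups

All ultraproducts are taken along a free ultrafilter on the positive integers.

### 1. A hyperlinear labeling gives approximate protocols

Let the labels $g_a$ be distinct unitaries in a tracial ultraproduct $(\mathcal Q,\tau)$ of matrix algebras $M_{D_k}$. Run the protocol of §IV A with $\mathcal K_0=L^2(\mathcal Q,\tau)$. The two copies of $G$ act by left and right multiplication, and the unit vector $g_a$ replaces $|\omega_a\rangle$. The map $J_0$ is still an isometry, and $\delta_i(X)J_0=J_0X$ still holds. The protocol therefore implements

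$$\mathcal G(\rho)=\sum_{a,b}\tau(g_b^\dagger g_a)\,E_a\rho E_b.$$

The operators (7) are unitary matrices over $\mathcal Q$ and over its opposite algebra. By polar decomposition they lift to sequences of unitary matrices over $M_{D_k}$ and its opposite. The ancilla vector $J_0\chi$ has entries in $\mathcal Q$, so it lifts to a bounded sequence, which we normalize.

Left and right multiplication act on the two factors of $L^2(M_{D_k})\cong\mathbb C^{D_k}\otimes\mathbb C^{D_k}$. Each lift is thus a tensor product protocol. The matrix elements of its superoperator are finite sums of normalized traces of products of the lifted entries. They converge along the ultrafilter to those of $\mathcal G$, so $\mathcal G\in\overline{\mathsf L}$.

The class $\mathsf L$ is closed under mixing and composition [1], and hence so is $\overline{\mathsf L}$. For $a\ne b$, the number $\tau(g_b^\dagger g_a)$ lies in the closed unit disk and differs from $1$. The powers of $(\mathrm{id}+\mathcal G)/2$ therefore converge to $\mathcal E$, and $\mathcal E\in\overline{\mathsf L}$.

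### 2. Approximate protocols give a hyperlinear labeling

Take a sequence of tensor product protocols whose superoperators converge to $\mathcal E$. Let $\mathcal D_A$ and $\mathcal D_B$ be the C\*-algebras of bounded sequences in $B(\mathcal K_A^k)$ and $B(\mathcal K_B^k)$. They act on the ultraproduct $\mathcal K$ of the ancilla spaces and generate commuting von Neumann algebras. The sequences of unitaries and of ancilla vectors define a protocol on $\mathcal K$ that implements $\mathcal E$ exactly. The same construction proves $\overline{\mathsf L}\subseteq\mathsf C$ for any number of parties.

We show that for this protocol the $\kappa_a$ of (13) generate a hyperlinear group. Its product with $\mathbb Z^2$ is then hyperlinear as well.

Formula (5) can be evaluated term by term in the sequence, and so defines a contraction in $\mathcal D_A$. By composing such contractions we obtain, for $a,b$ in one column, a contraction $t_{ab}\in\mathcal D_A$ with $t_{ab}\varphi_b=\varphi_a$. It satisfies $t_{ab}p_b=u_{ab}$. For $a,b$ in one row we similarly obtain a contraction $s_{ab}\in\mathcal D_B$ with $s_{ab}\varphi_b=\varphi_a$. Put

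$$X_a=t_{oa'}t_{aa''},\qquad Y_a=s_{oa''}s_{aa'}.$$

Then $X_ap_o=\kappa_a$. Since the contraction $X_a$ maps $p_o\mathcal K$ unitarily onto itself, it commutes with $p_o$.

Using $\varphi_o=s_{oa''}\varphi_{a''}=t_{oa'}\varphi_{a'}$, we find

$$X_a\varphi_o=t_{oa'}s_{oa''}\varphi_a=Y_a\varphi_o.$$

This is a unit vector, so both $X_a^\dagger X_a$ and $Y_a^\dagger Y_a$ fix $\varphi_o$. Consequently

$$X_a^\dagger\varphi_o=X_a^\dagger Y_a^\dagger Y_a\varphi_o=Y_a^\dagger X_a^\dagger X_a\varphi_o=Y_a^\dagger\varphi_o.$$

For every $Z\in\mathcal D_A$ it follows that

$$\mu_o(X_aZ)=\langle\varphi_o|Y_aZ|\varphi_o\rangle=\langle\varphi_o|ZY_a|\varphi_o\rangle=\mu_o(ZX_a). \tag{15}$$

Let $\mathcal X\subseteq\mathcal D_A$ be the unital C\*-algebra generated by the $X_a$. Regard $\mathcal D_A$ as the block diagonal operators on $\bigoplus_k\mathcal K_A^k$, and extend $\mu_o$ to all bounded operators on that space by first taking the block diagonal part. By (15), the extension satisfies $\mu_o(XZ)=\mu_o(ZX)$ for every $X\in\mathcal X$ and every bounded $Z$. By definition, this makes $\mu_o$ an *amenable trace* on $\mathcal X$.

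We use the following theorem [22, Theorem 6.2.7]. For an amenable trace on a separable unital C\*-algebra, there is a sequence of unital completely positive maps into matrix algebras that asymptotically preserve the trace and are asymptotically multiplicative in the normalized Hilbert–Schmidt norm. These maps define a trace-preserving unital $*$-homomorphism $\theta$ from $\mathcal X$ into a tracial matrix ultraproduct.

For any polynomial $q$ in the generators and their adjoints,

$$\|\theta(q(X))\|_2=\|q(X)\varphi_o\|=\|q(\kappa)\varphi_o\|,$$

where constants in $q(\kappa)$ are read as multiples of $p_o$. The state $\mu_o$ is faithful on $p_o\mathcal Mp_o$, so the right side vanishes exactly when $q(\kappa)=0$. The $\theta(X_a)$ are therefore unitaries that satisfy precisely the same relations as the $\kappa_a$, and the group they generate is hyperlinear. This completes the proof of Theorem 3. ∎

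## References

[1] D. Beckman, D. Gottesman, M. A. Nielsen and J. Preskill, "Causal and localizable quantum operations," Phys. Rev. A **64**, 052309 (2001), quant-ph/0102043.

[2] Y. Aharonov, D. Z. Albert and L. Vaidman, Phys. Rev. D **34**, 1805 (1986).

[3] R. D. Sorkin, "Impossible measurements on quantum fields," gr-qc/9302018; S. Popescu and L. Vaidman, Phys. Rev. A **49**, 4331 (1994).

[4] T. Eggeling, D. Schlingemann and R. F. Werner, Europhys. Lett. **57**, 782 (2002).

[5] L. Vaidman, Phys. Rev. Lett. **90**, 010402 (2003).

[6] S. Akibue and J. Miyazaki, "Localization of joint quantum measurements on $\mathbb C^d\otimes\mathbb C^d$ by entangled resources with Schmidt number at most $d$," arXiv:2601.02660.

[7] A. Younis, "Localizable bipartite rank-one ideal measurements have a block-replicated nice-Bell structure," arXiv:2609.22181.

[8] W. Slofstra, "The set of quantum correlations is not closed," Forum Math. Pi **7**, e1 (2019).

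[9] Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, "MIP\* = RE," arXiv:2001.04383.

[10] J. Mandrysch, R. Simmons and M. Navascués, "Causality and realizability of local operations in quantum field theory," arXiv:2607.12976.

[11] R. Cleve and R. Mittal, arXiv:1209.2729; R. Cleve, L. Liu and W. Slofstra, J. Math. Phys. **58**, 012202 (2017).

[12] S.-J. Kim, V. Paulsen and C. Schafhauser, J. Math. Phys. **59**, 032201 (2018).

[13] A. I. Mal'cev, Mat. Sbornik **8**, 405 (1940).

[14] E. Knill, "Non-binary unitary error bases and quantum codes," quant-ph/9608048.

[15] Yu. A. Bahturin, S. K. Sehgal and M. V. Zaicev, J. Algebra **241**, 677 (2001); Yu. A. Bahturin and M. V. Zaicev, Canad. Math. Bull. **45**, 499 (2002).

[16] T. Evans, J. London Math. Soc. **28**, 76 (1953); R. Hirsch and M. Jackson, J. Symbolic Logic **77**, 1211 (2012).

[17] V. Alekseev, J. Liu and A. Thom, "Spectral gap, internality of relative commutants, and non-hyperlinear groups," arXiv:2609.37761.

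[18] G. Baumslag and D. Solitar, Bull. Amer. Math. Soc. **68**, 199 (1962); F. Rădulescu, math/0004172.

[19] V. Capraro and M. Lupini, *Introduction to Sofic and Hyperlinear Groups and Connes' Embedding Conjecture*, Lecture Notes in Mathematics 2136 (Springer, 2015).

[20] A. M. Slobodskoi, Algebra i Logika **20**, 207 (1981); see also M. R. Bridson and H. Wilton, Invent. Math. **202**, 839 (2015).

[21] O. G. Kharlampovich, Izv. Akad. Nauk SSSR Ser. Mat. **45**, 852 (1981).

[22] N. P. Brown and N. Ozawa, *C\*-Algebras and Finite-Dimensional Approximations* (American Mathematical Society, 2008).
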